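\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{esint}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BV}{\mathrm{BV}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{BV functions on Sierpi\'nski carpets:\\
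nonlocal functionals and the structure of boundaries
\footnote{{\it Keywords\,}: function of bounded variation, nonlocal functional,
Sierpi\'nski carpet, topological Hausdorff dimension, Poincar\'e inequality}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize BV functions via nonlocal functionals on all generalized Sierpi\'nski carpets, in every dimension. The critical exponent is $\dim_H X-\dim_{tH}X+1$, where $\dim_{tH}$ is the topological Hausdorff dimension. This is the value conjectured by Alonso-Ruiz, Baudoin, Chen, Rogers, Shanmugalingam, and Teplyaev. At this exponent, the nonlocal perimeter of an arbitrary measurable set is comparable to a Hausdorff measure of its measure-theoretic boundary. On the standard carpet we also prove a counterpart of De Giorgi's structure theorem: up to a null set, every boundary of finite measure lies on countably many horizontal, vertical, and diagonal segments. Consequently every BV function there is of pure jump type. A counterexample shows that this last property depends on the carpet.
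\end{abstract}

\section{Introduction}

Let $f\in L^1(\R^d)$. By the results of Bourgain--Brezis--Mironescu \cite{BBM} and D\'avila \cite{Dav}, combined with the coarea formula and the theorems of De Giorgi and Federer,
\begin{equation}\label{eq:Euclid}
\lim_{r\to0}\frac1r\int_{\R^d}\fint_{B(y,r)}|f(x)-f(y)|\,dx\,dy
=K_d\int_{\R}\cH^{d-1}(\partial^*\{f>t\})\,dt,
\end{equation}
where $\partial^*$ is the measure-theoretic boundary. Both sides are finite exactly when $f$ has bounded variation.

Brezis \cite{Bre} proposed studying such formulas in metric measure spaces. When the measure is doubling and the space supports a $(1,1)$-Poincar\'e inequality, the two sides of \eqref{eq:Euclid} remain comparable. The left-hand side was related to the total variation by Marola--Miranda--Shanmugalingam \cite{MMS}, the fractional kernel was treated by Di Marino--Squassina \cite{DiMaS}, and general mollifiers by Lahti--Pinamonti--Zhou \cite{LPZ}, who also showed that comparability cannot be improved to equality. The right-hand side was related to the total variation by Ambrosio \cite{Amb} and Lahti \cite{Lah1}.

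These results do not reach the Sierpi\'nski carpet, where the energies defined by upper gradients vanish identically. Nonlocal functionals still make sense there, with $1/r$ replaced by another power. For $1<p<\infty$ they characterize the Sobolev spaces constructed by Kusuoka--Zhou \cite{KZ}, Shimizu \cite{Shi}, Kigami \cite{Kig}, and Murugan--Shimizu \cite{MS}; see also Baudoin \cite{Bau}. The discrete $p$-Poincar\'e inequalities behind these constructions were recently proved for all generalized Sierpi\'nski carpets and all $p>1$ in \cite{PI}.

The case $p=1$ was studied by Alonso-Ruiz, Baudoin, Chen, Rogers, Shanmugalingam, and Teplyaev \cite{ABCRST}. Their theory of BV functions rests on a weak Bakry--\'Emery condition with a critical exponent. This condition holds on nested fractals, but it is not known on carpets. For generalized Sierpi\'nski carpets they conjectured a formula for the critical $L^1$ exponent in terms of the topological Hausdorff dimension $\dim_{tH}$ of Balka--Buczolich--Elekes \cite{BBE}; see \cite[Section 5]{ABCRST}.

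In this paper we prove that formula, and we determine what happens at the critical exponent. No assumption on the heat semigroup is needed. Let $X\subset\R^d$ be a generalized Sierpi\'nski carpet with its natural measure $\mu$; the definitions are in Section \ref{sec:def}. Put
\begin{equation}\label{eq:exponents}
Q:=\dim_H X,\qquad D:=\dim_{tH}X-1,\qquad \alpha:=Q-D .
\end{equation}
For $f\in L^1(X)$, $r>0$, and a Borel set $A$, let
\begin{align*}
J_r(f)&:=\frac1{r^{\alpha}}\int_X\fint_{B(y,r)}|f(x)-f(y)|\,d\mu(x)\,d\mu(y),\\
\Vert Df\Vert(A)&:=\int_{\R}\cH^D(A\cap\partial^*\{f>t\})\,dt .
\end{align*}
We write $f\in\BV(X)$ if $\Vert Df\Vert(X)<\infty$. Our first result applies, for instance, to the standard carpet and to the Menger sponge.

\begin{theorem}\label{thm:main}
Let $X\subset\R^d$, $d\ge2$, be a generalized Sierpi\'nski carpet. There is a constant $C$ such that for every $f\in L^1(X)$,
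\begin{equation}\label{eq:main}
C^{-1}\Vert Df\Vert(X)\le\liminf_{r\to0}J_r(f)\le\sup_{r>0}J_r(f)\le C\Vert Df\Vert(X),
\end{equation}
and for every $x\in X$ and $r>0$,
\begin{equation}\label{eq:SP}
\Vert f-f_{B(x,r)}\Vert_{L^{Q/D}(B(x,r))}\le C\Vert Df\Vert(B(x,Cr)).
\end{equation}
Moreover, $\BV(X)$ is dense in $L^1(X)$.
\end{theorem}

No finiteness is assumed in \eqref{eq:main}. For characteristic functions it therefore includes Federer's criterion: a measurable set $E$ satisfies $\sup_rJ_r(\chi_E)<\infty$ if and only if $\cH^D(\partial^*E)<\infty$.

Our second result describes these sets on the standard carpet, where $D=\log2/\log3$. Let $L$ be the set of points of the carpet that lie on one of the two midlines or two diagonals of some square retained in the construction. Thus $L$ is a countable union of copies of the middle-thirds Cantor set. We denote the approximate upper and lower limits of $f$ by $f^\vee$ and $f^\wedge$.

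\begin{theorem}\label{thm:structure}
Let $X$ be the standard Sierpi\'nski carpet. If $E\subset X$ is measurable and $\cH^D(\partial^*E)<\infty$, then
\[
\cH^D(\partial^*E\setminus L)=0 .
\]
For every $f\in\BV(X)$ and every Borel set $A$,
\begin{equation}\label{eq:jump}
\Vert Df\Vert(A)=\int_{A\cap L\cap\{f^\wedge<f^\vee\}}(f^\vee-f^\wedge)\,d\cH^D .
\end{equation}
In particular, every continuous function in $\BV(X)$ is constant.
\end{theorem}

This separates $p=1$ from all $p>1$, for which continuous functions are dense in the Sobolev space of the carpet \cite[Theorem 1.1]{MS}.

Section \ref{sec:def} contains the definitions. In Section \ref{sec:prelis} we prove a discrete $1$-Poincar\'e inequality whose constant is the size of a minimal cut. The proof connects an arbitrary cell to the rest of the carpet by reflected copies of shorter and shorter pieces of one curve. The use of reflections on carpets goes back to Barlow--Bass \cite{BB} and Kusuoka--Zhou \cite{KZ}, and the folding of curves onto a chamber to Bourdon--Kleiner \cite{BK}. We do not use the results for $p>1$. The upper and lower bounds in \eqref{eq:main} are proved in Sections \ref{sec:upper} and \ref{sec:lower}. Other kernels, including the heat kernel, are treated in Section \ref{sec:cor}. Theorem \ref{thm:structure} is proved in Section \ref{sec:structure}, and in Section \ref{sec:counter} we exhibit a carpet that has nonconstant continuous BV functions.

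\section{Notation and definitions}\label{sec:def}

We equip $\R^d$ with the maximum norm; another norm would only change the constants. The letters $C,c$ denote positive constants that depend only on the carpet, unless stated otherwise.

Fix integers $d\ge2$ and $\ell\ge3$. A family of closed grid cubes of equal size is \emph{face-connected} if any two members can be joined by a sequence of members in which consecutive cubes share a $(d-1)$-dimensional face. Divide $[0,1]^d$ into $\ell^d$ closed cubes of side $1/\ell$, and let $\cQ_1$ be a proper subfamily with $N$ members and union $X_1$. We make the usual assumptions, see \cite{BB,BBKT}:
\begin{enumerate}[(1)]
\item $X_1$ is invariant under all symmetries of $[0,1]^d$;
\item $\cQ_1$ is face-connected;
\item the members of $\cQ_1$ that contain any given point form a face-connected family;
\item $X_1$ contains the edges of $[0,1]^d$.
\end{enumerate}
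Let $\cQ_0:=\{[0,1]^d\}$, and obtain $\cQ_{n+1}$ by replacing each cube of $\cQ_n$ with a scaled copy of $\cQ_1$. The members of $\cQ_n$ are called \emph{$n$-cells}, and $X_n$ is their union. We use the words child, parent, and ancestor in the obvious way. The set $X:=\bigcap_nX_n$ is a \emph{generalized Sierpi\'nski carpet}. The standard carpet is the case $d=2$, $\ell=3$, $N=8$.

The self-similar probability measure $\mu$ on $X$ gives mass $N^{-n}$ to each $n$-cell and no mass to cell boundaries. It is Ahlfors $Q$-regular, with $N=\ell^Q$. We regard $\mu$ as a measure on $\R^d$, and we identify a family of cells with its union when integrating. We write $f_A:=\fint_Af\,d\mu$, and call $(\chi_E)_A$ the \emph{density} of $E$ in $A$. For a $k$-cell $P$, let $P^*$ be the family of $k$-cells that meet $P$, and let $B_P$ be the closed ball of radius $3\ell^{-k}$ concentric with $P$. A \emph{chain} is a finite sequence of $n$-cells in which consecutive cells meet.

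\begin{lemma}\label{lem:cells}
\begin{enumerate}[(a)]
\item The children of the cells in a face-connected family form a face-connected family.
\item The $n$-cells containing a given point form a face-connected family. In particular, $P^*$ is face-connected for every cell $P$.
\item Two $n$-cells at distance at most $2\ell^{-n}$ are joined by a chain of at most $2N$ cells.
\end{enumerate}
\end{lemma}
\begin{proof}
By (4), every cell has a child at each of its vertices. Together with (2) this gives (a). It also gives (c), since the two parents meet and hence share a vertex. Claim (b) follows from (3) by induction. Indeed, if two cells containing $x$ share a face, then the reflection in that face takes a child containing $x$ to another child containing $x$, and these two children share a face.
\end{proof}

For a function $u$ on $n$-cells, we define the energy
\[
\cE(u):=\sum_{q\cap q'\ne\emptyset}|u(q)-u(q')|,
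\]
where the sum is over unordered pairs of $n$-cells. If $\cP$ is a family of larger cells, then $\cE(u;\cP)$ is the same sum restricted to descendants of members of $\cP$. For $U\subset\cQ_n$ we write $\cE(U):=\cE(\chi_U)$. This is the number of \emph{boundary pairs} of $U$, that is, of pairs of intersecting cells $q\in U$, $q'\notin U$. For $f\in L^1(X)$, let $f_n$ be the function $q\mapsto f_q$ on $\cQ_n$. Viewed as functions on $X$, these converge to $f$ in $L^1(X)$ and almost everywhere.

A chain is \emph{crossing} if it meets both $\{x_1=0\}$ and $\{x_1=1\}$. Let $c_n$ be the least cardinality of a family of $n$-cells that contains a member of every crossing chain. By Menger's theorem, there are $c_n$ crossing chains no two of which have a cell in common. We have
\begin{equation}\label{eq:cn crude}
2^n\le c_n\le(N/\ell)^n .
\end{equation}
For the lower bound, (4) provides at least $2^n$ complete rows of $n$-cells. For the upper bound, take the least populated of the $\ell^n$ layers perpendicular to the first axis.

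The \emph{measure-theoretic boundary} $\partial^*E$ of a measurable set $E\subset X$ consists of the points at which both $E$ and $X\setminus E$ have positive upper density with respect to $\mu$. The integrand in the definition of $\Vert Df\Vert$ is the Hausdorff measure of a section of a Borel set, and so it is measurable, see \cite{Del}. The \emph{topological Hausdorff dimension} \cite{BBE} is
\[
\dim_{tH}X:=1+\inf\{s\colon X\text{ has a basis of open sets }O\text{ with }\dim_H\partial O\le s\},
\]
where boundaries are taken relative to $X$.

We record two standard density theorems, see \cite[Chapter 6]{Mat}.

\begin{lemma}\label{lem:density}
Let $s>0$ and let $A\subset\R^d$ be a Borel set.
\begin{enumerate}[(a)]
\item If $\nu$ is a finite Borel measure and $\limsup_{r\to0}r^{-s}\nu(B(x,r))\ge t>0$ for all $x\in A$, then $\cH^s(A)\le C_s t^{-1}\nu(\R^d)$.
\item If $\cH^s(A)<\infty$, then $\limsup_{r\to0}r^{-s}\cH^s(A\cap B(x,r))$ is at most $C_s$ for $\cH^s$-a.e. $x\in A$, and is zero for $\cH^s$-a.e. $x\notin A$.
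\end{enumerate}
\end{lemma}

\section{Preliminary results}\label{sec:prelis}

For $x\in\R^d$, let $\phi(x)$ be the increasing rearrangement of the numbers $\dist(x_i,\Z)$. Then $\phi$ is a continuous map onto the simplex
\[
\Delta:=\{0\le x_1\le\dots\le x_d\le1/2\}.
\]
The images of $\Delta$ under signed permutations of the coordinates and integer translations are called \emph{chambers}. Each unit grid cube is tiled by $2^dd!$ chambers, and $\phi$ maps each chamber isometrically onto $\Delta$. Put $\phi_j(x):=\phi(\ell^jx)$.

If $\phi_j(z)=\phi_j(z')$, then also $\phi_{j+1}(z)=\phi_{j+1}(z')$. If in addition $z,z'$ lie in $j$-cells $P,P'$, then some isometry of $P$ onto $P'$ takes $z$ to $z'$. By condition (1), this isometry takes descendants of $P$ to descendants of $P'$.

\begin{lemma}\label{lem:fold}
Let $\gamma$ be a compact curve with $\diam\gamma\ge\ell^{-j}$, and let $S$ be the union of a face-connected family of grid cubes of side $\ell^{-j}$. Then $S\cap\phi_j^{-1}(\phi_j(\gamma))$ is connected.
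\end{lemma}
\begin{proof}
We can assume that $j=0$. We claim that $\phi(\gamma)$ meets every facet of $\Delta$. If it misses $\{x_1=0\}$, then no coordinate is ever an integer on $\gamma$. If it misses $\{x_d=1/2\}$, then no coordinate is ever in $\Z+1/2$. If it misses $\{x_i=x_{i+1}\}$, then the set of the $i$ indices $m$ with the smallest values of $\dist(x_m,\Z)$ is locally constant on $\gamma$, and hence constant. These coordinates avoid $\Z+1/2$, and the others avoid $\Z$. In every case each coordinate stays in an open interval of length one, which contradicts $\diam\gamma\ge1$.

The set in question consists of one copy of $\phi(\gamma)$ in each chamber of $S$. By the claim, the copies in two chambers with a common facet intersect. Any two chambers of $S$ are joined by a sequence of chambers of $S$ in which consecutive ones have a common facet.
\end{proof}

\begin{proposition}\label{prop:PI}
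Let $\cP$ be a face-connected family of at most $3^d$ $k$-cells, let $n\ge1$, and let $u$ be a function on $(k+n)$-cells. Then
\[
c_n\fint_{\cP}|u-u_{\cP}|\,d\mu\le C\,\cE(u;\cP).
\]
\end{proposition}
\begin{proof}
After scaling, $\cP$ consists of unit cubes, each carrying a copy of $X_n$. We number the generations of their descendants from $0$ to $n$. For an $n$-cell $q$ of $\cP$, let $g(q)$ be the maximum of $|u(q)-u(q')|$ over the $n$-cells $q'$ of $\cP$ that meet $q$. Then $\sum_qg(q)\le2\cE(u;\cP)$. If $Y$ is a connected subset of the union of these cells, then the values of $u$ on any two cells meeting $Y$ differ by at most $\sum_{q\cap Y\ne\emptyset}g(q)$.

Fix a crossing chain in $\cQ_n$, and a curve $\gamma$ in its union that joins $\{x_1=0\}$ to $\{x_1=1\}$. Let $t\in[0,1]$ and choose $x\in\gamma$ with $x_1=t$. For $1\le j\le n$, let $\gamma_j$ be a subcurve that starts at $x$ and stops when it first reaches distance $\ell^{-j}$ from $x$.

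Let $y$ be an $n$-cell of $\cP$, and let $y_j$ be its ancestor of generation $j$, with $y_n=y$. Let $S_1$ be the union of all $1$-cells of $\cP$, and for $j\ge2$ let $S_j$ be the union of the children of $y_{j-1}$. By Lemmas \ref{lem:cells} and \ref{lem:fold}, the sets
\[
Y_j(y):=S_j\cap\phi_j^{-1}(\phi_j(\gamma_j)),\qquad 1\le j\le n,
\]
are connected. They lie in the union of the $n$-cells of $\cP$, since $\gamma_j\subset X_n$. Choose $z_j\in y_j$ with $\phi_j(z_j)=\phi_j(x)$. Then $z_j$ lies in an $n$-cell contained in $y_j$, and $z_j\in Y_j(y)$. If $j<n$, then $\phi_{j+1}(z_j)=\phi_{j+1}(x)$, and so also $z_j\in Y_{j+1}(y)$. Thus $\bigcup_jY_j(y)$ is connected and meets $y$. The set $Y_1$ does not depend on $y$. If $a$ is the value of $u$ on a fixed cell meeting $Y_1$, we obtain
\begin{equation}\label{eq:pointwise}
|u(y)-a|\le\sum_{j=1}^n\ \sum_{q\cap Y_j(y)\ne\emptyset}g(q).
\end{equation}

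For an $n$-cell $q$ of $\cP$ and $q'\in\cQ_n$, write $q\sim_jq'$ if some isometry between their ancestors of generation $j$ takes $q$ to $q'$. Define
\[
G_j(q'):=N^{-j}\sum_{q\sim_jq'}g(q).
\]
Each $q$ is related to at most $2^dd!\,N^j$ cells $q'$, and therefore
\begin{equation}\label{eq:Gj}
\sum_{q'\in\cQ_n}G_j(q')\le C\,\cE(u;\cP).
\end{equation}
If $q$ meets $Y_j(y)$, then $q\sim_jq'$ for some $q'$ that meets $\gamma_j$. Moreover, a fixed $q$ meets $S_j$ for a proportion at most $CN^{-j}$ of the cells $y$. Averaging \eqref{eq:pointwise} over $y$ gives
\[
\fint_{\cP}|u-u_{\cP}|\,d\mu\le2\fint_{\cP}|u-a|\,d\mu
\le C\sum_{j=1}^n\ \sum_{q'\cap\gamma\cap\{|x_1-t|\le\ell^{-j}\}\ne\emptyset}G_j(q').
\]
A given $q'$ appears in the $j$th sum only for $t$ in an interval of length $3\ell^{-j}$. Integrating over $t$, we get
\[
\fint_{\cP}|u-u_{\cP}|\,d\mu\le C\sum_{j=1}^n\ell^{-j}\sum_{q'\cap\gamma\ne\emptyset}G_j(q').
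\]
Finally, sum this inequality over $c_n$ crossing chains without common cells. Each $q'$ meets at most $3^d$ of the corresponding curves, so the claim follows from \eqref{eq:Gj}.
\end{proof}

Let $u_k$ denote the averages of $u$ on $k$-cells. Applying the proposition to each family $P^*$ and summing, we obtain
\begin{equation}\label{eq:coarsen}
c_n\,\cE(u_k)\le C\,\cE(u)\quad\text{for every function }u\text{ on }\cQ_{k+n}.
\end{equation}
The next lemma passes from a coarse scale to a fine one.

\begin{lemma}\label{lem:refine}
Let $U\subset\cQ_k$ and $n\ge1$. There is a family $U^{[n]}\subset\cQ_{k+n}$ that contains every $(k+n)$-cell meeting a cell of $U$, lies in the open $\ell^{-k}$-neighborhood of $U$, and satisfies
\[
\cE(U^{[n]})\le Cc_n\,\cE(U).
\]
\end{lemma}
\begin{proof}
Take $Z\subset\cQ_n$ of cardinality $c_n$ that contains a member of every crossing chain. Let $W_n$ consist of the cells that meet $\{x_1=0\}$, together with those that can be joined to $\{x_1=0\}$ by a chain avoiding $Z$. No cell of $W_n$ meets $\{x_1=1\}$. Every boundary pair of $W_n$ has a member in $Z$, so that $\cE(W_n)\le Cc_n$.

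Let $P$ be a $k$-cell, and use coordinates in which $P=[0,1]^d$. For $1\le i\le d$, let
\[
\psi_i(x):=\big(\dist(x_i,[0,1]),\,(\dist(x_m,2\Z))_{m\ne i}\big).
\]
This map takes each $(k+n)$-cell in the two layers $\{-1\le x_i\le0\}$ and $\{1\le x_i\le2\}$ onto an $n$-cell. Put $h_i(q):=\chi_{W_n}(\psi_i(q))$ for these cells, $h_i:=1$ on the cells in $\{0\le x_i\le1\}$, and $h_i:=0$ on all other cells. Let $A_P:=\{q\colon h_1(q)=\dots=h_d(q)=1\}$. Then $A_P$ contains all cells meeting $P$, and it lies in $(-1,2)^d$. The values of $h_i$ match across the hyperplanes $x_i=-1,0,1,2$. Hence each boundary pair of $A_P$ is mapped by some $\psi_i$ to a boundary pair of $W_n$. These maps have bounded multiplicity on $[-1,2]^d$, and so $\cE(A_P)\le Cc_n$.

Let $U^{[n]}:=\bigcup_{P\in U}A_P$. A boundary pair $q\in U^{[n]}$, $q'\notin U^{[n]}$ is a boundary pair of $A_P$ for some $P\in U$. The $k$-cell containing $q'$ meets $P$ and does not belong to $U$. Thus at most $\cE(U)$ cells $P$ occur in this way.
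\end{proof}

\begin{proposition}\label{prop:cn}
There is $\lambda\in[2,N/\ell]$ such that $C^{-1}\lambda^n\le c_n\le C\lambda^n$ for all $n\ge1$.
\end{proposition}
\begin{proof}
Let $k,n\ge1$, and let $W_k$ be as in the previous proof. The family $W_k^{[n]}$ contains all cells meeting $\{x_1=0\}$ and none meeting $\{x_1=1\}$. Every crossing chain therefore contains one of its boundary pairs, and so $c_{k+n}\le Cc_kc_n$. By Fekete's lemma, $\lambda:=\lim_nc_n^{1/n}$ exists and $c_n\ge C^{-1}\lambda^n$. The bounds on $\lambda$ follow from \eqref{eq:cn crude}.

Next let $U$ consist of the single $1$-cell at the origin, and let $u$ be the characteristic function of $U^{[k+n-1]}$. It equals $1$ on that cell and $0$ on the $1$-cell at the opposite vertex. Proposition \ref{prop:PI}, \eqref{eq:coarsen}, and Lemma \ref{lem:refine} give
\[
c_kc_n\le Cc_n\,\cE(u_k)\le C\,\cE(u)\le Cc_{k+n-1}.
\]
Thus the sequence $c_{n+1}/C$ is supermultiplicative, and Fekete's lemma gives the upper bound.
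\end{proof}

From now on we define $D$ by $\lambda=\ell^D$, and we let $\alpha=Q-D$. Thus $D>0$ and $\alpha\ge1$. Proposition \ref{prop:tH} will show that this agrees with \eqref{eq:exponents}. For $f\in L^1(X)$, put
\[
V_n(f):=\lambda^{-n}\cE(f_n).
\]
For a $k$-cell $P$ and $n>k$, the results above give
\begin{equation}\label{eq:PI}
\fint_{P^*}|f_n-f_{P^*}|\,d\mu\le C\lambda^{k-n}\cE(f_n;P^*).
\end{equation}
Summing over $P$, we also have
\begin{equation}\label{eq:WM}
V_k(f)\le CV_n(f)\qquad\text{and}\qquad\Vert f_n-f_k\Vert_{L^1(X)}\le C\ell^{-k\alpha}V_n(f).
\end{equation}

\section{Upper bound of Theorem \ref{thm:main}}\label{sec:upper}

Fix a measurable set $E\subset X$, and let $\theta:=(2N3^d)^{-1}$.

\begin{definition}
A cell $P$ is \emph{mixed} if the density of $E$ in $P^*$ lies in $[\theta,1-\theta]$. We denote by $\Sigma_E$ the set of points of $X$ that belong to $B_P$ for infinitely many mixed cells $P$.
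\end{definition}

Then $\Sigma_E$ is a Borel subset of $\partial^*E$. Let $U_m$ be the family of $m$-cells in which $E$ has density at least $1/2$. Both members of a boundary pair of $U_m$ are mixed, and $\chi_{U_m}\to\chi_E$ in $L^1(X)$.

The next proof finds an uncovered boundary point by means of nested balls. Arguments of this kind are known in spaces with a Poincar\'e inequality, from Lahti \cite{Lah2} and from a short proof of Federer's criterion due to Eriksson-Bique.

\begin{lemma}\label{lem:mixed}
If $P$ is a mixed $k$-cell, then $\cH^D(\Sigma_E\cap B_P)\ge c\lambda^{-k}$.
\end{lemma}
\begin{proof}
Let $\eps>0$ be a small constant, and suppose that $\Sigma_E\cap B_P$ is covered by open balls $B_i$ of radii $r_i$ with $\sum_ir_i^D<\eps\lambda^{-k}$. Call a mixed $n$-cell $R$ \emph{good} if
\[
\sum_{B_i\cap B_R\ne\emptyset}r_i^D<\eps\lambda^{-n}.
\]
Thus $P$ is good. We will show that for every good cell $R$ there is a smaller good cell $R'$ inside $R^*$. Since $B_{R'}\subset B_R$, iteration produces nested balls that shrink to a point of $\Sigma_E\cap B_P$. This point belongs to some $B_i$. Then $r_i^D<\eps\lambda^{-n}$ for arbitrarily large $n$, which is a contradiction.

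Let $R$ be a good $n$-cell, and discard the balls that do not meet $B_R$. Take $m$ much larger than $n$. Call $B_i$ large if $r_i\ge\ell^{1-m}$, and small otherwise. For a large ball, choose $k_i<m$ with $\ell^{-k_i}\le r_i<\ell^{1-k_i}$, and apply Lemma \ref{lem:refine} to the boundedly many $k_i$-cells meeting $2B_i$. This gives a family of $m$-cells. Let $W$ be the union of these families. It contains every $m$-cell $R'$ for which $B_{R'}$ meets a large ball, and
\[
\cE(W)\le C\lambda^m\sum_ir_i^D\le C\eps\lambda^{m-n},\qquad
\mu(W)\le C\sum_ir_i^Q\le C\eps^{Q/D}N^{-n}.
\]
If $\eps$ is small and $m$ is large, the density of $U_m\cup W$ in $R^*$ lies in $[\theta/2,1-\theta/2]$. By \eqref{eq:PI}, the family $U_m\cup W$ then has at least $c\lambda^{m-n}$ boundary pairs inside $R^*$. Each of them is either a boundary pair of $W$, or a boundary pair of $U_m$ with both members outside $W$. Decreasing $\eps$ if necessary, we find at least $c\lambda^{m-n}$ mixed $m$-cells $R'$ inside $R^*$ such that $B_{R'}$ meets no large ball.

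Each small ball meets at most $C$ of the balls $B_{R'}$. Hence one of these cells satisfies
\[
\sum_{B_i\cap B_{R'}\ne\emptyset}r_i^D\le C\lambda^{n-m}\sum_{r_i<\ell^{1-m}}r_i^D .
\]
The last sum tends to zero as $m\to\infty$, while $n$ is fixed. Thus $R'$ is good if $m$ is large enough.
\end{proof}

We deduce a relative isoperimetric inequality.

\begin{proposition}\label{prop:iso}
For every cell $P$,
\begin{equation}\label{eq:iso}
\min\{\mu(P^*\cap E),\mu(P^*\setminus E)\}^{D/Q}\le C\,\cH^D(\Sigma_E\cap2B_P).
\end{equation}
\end{proposition}
\begin{proof}
If $P$ is mixed, this is Lemma \ref{lem:mixed}. Otherwise, passing to the complement if necessary, we can assume that the density of $E$ in $P^*$ is less than $\theta$. It is then less than $1/2$ in each cell of $P^*$. For $\mu$-a.e. $x\in E\cap P^*$, there is a largest cell inside $P^*$ that contains $x$ and in which the density is at least $1/2$. In its parent $R$ the density lies in $[1/(2N),1/2)$. Thus $R$ is mixed, and $B_R\subset2B_P$.

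By the $5$-covering theorem we can choose such cells $R_j$, of generations $n_j$, so that the balls $B_{R_j}$ are disjoint and the balls $5B_{R_j}$ cover almost all of $E\cap P^*$. Since $D\le Q$, Lemma \ref{lem:mixed} gives
\[
\mu(E\cap P^*)^{D/Q}\le C\Big(\sum_jN^{-n_j}\Big)^{D/Q}\le C\sum_j\lambda^{-n_j}\le C\,\cH^D(\Sigma_E\cap2B_P).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:upper}
For every $f\in L^1(X)$ and $r>0$, we have $J_r(f)\le C\Vert Df\Vert(X)$. Moreover, \eqref{eq:SP} holds.
\end{theorem}
\begin{proof}
Choose $k\ge0$ with $\ell^{-k-1}<\min\{r,1\}\le\ell^{-k}$. If $y\in X$ lies in the $k$-cell $P$, then $X\cap B(y,r)$ is contained in $P^*$. Denote the minimum in \eqref{eq:iso} by $m_P$. Since $m_P\le C\ell^{-kQ}$, we have $m_P\le C\ell^{-k\alpha}m_P^{D/Q}$. The balls $2B_P$ have bounded overlap, and so
\[
J_r(\chi_E)\le C\ell^{k\alpha}\sum_{P\in\cQ_k}m_P\le C\sum_{P\in\cQ_k}\cH^D(\Sigma_E\cap2B_P)\le C\,\cH^D(\partial^*E).
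\]
The first claim now follows from the identity
\begin{equation}\label{eq:coarea}
J_r(f)=\int_{\R}J_r(\chi_{\{f>t\}})\,dt .
\end{equation}
If $a$ is a median of $f$ on $P^*$, then Minkowski's integral inequality and \eqref{eq:iso} give
\begin{align*}
\Vert f-a\Vert_{L^{Q/D}(P^*)}
&\le\int_a^\infty\mu(P^*\cap\{f>t\})^{D/Q}\,dt+\int_{-\infty}^a\mu(P^*\cap\{f\le t\})^{D/Q}\,dt\\
&\le C\Vert Df\Vert(2B_P).
\end{align*}
Since $2B_P\subset B(y,7\ell r)$, this implies \eqref{eq:SP}.
\end{proof}

\section{Lower bound of Theorem \ref{thm:main}}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For every measurable set $E\subset X$,
\[
\cH^D(\partial^*E)\le C\liminf_{n\to\infty}V_n(\chi_E)\le C\liminf_{r\to0}J_r(\chi_E).
\]
If $\cH^D(\Sigma_E)<\infty$, then $\cH^D(\partial^*E\setminus\Sigma_E)=0$.
\end{theorem}
\begin{proof}
We start with the last claim. Let $x\in\partial^*E$, choose nested $k$-cells $P_k$ containing $x$, and let $a_k$ be the density of $E$ in $P_k^*$. We have $a_{k+1}\le Ca_k$ and $1-a_{k+1}\le C(1-a_k)$. If $\min\{a_k,1-a_k\}\to0$, it follows that $a_k\to0$ or $a_k\to1$, contrary to $x\in\partial^*E$. Thus \eqref{eq:iso} gives
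\[
\limsup_{r\to0}r^{-D}\cH^D(\Sigma_E\cap B(x,r))>0,
\]
and the claim follows from Lemma \ref{lem:density}(b).

Write $f=\chi_E$. If $2\ell^{-n}<r\le2\ell^{1-n}$, then
\[
V_n(f)\le\lambda^{-n}N^{2n}\sum_{q\cap q'\ne\emptyset}\int_q\int_{q'}|f(x)-f(y)|\,d\mu(x)\,d\mu(y)\le CJ_r(f).
\]
This proves the second inequality. For the first, we can assume that $M:=\liminf_nV_n(f)<\infty$. For each pair of intersecting $n$-cells $q,q'$, place the mass $\lambda^{-n}|f_q-f_{q'}|$ at a point of $q\cap q'$. A subsequence of the resulting measures converges weakly to a measure $\nu$ of total mass $M$. Since the balls $B_P$ are closed, \eqref{eq:PI} yields
\[
\fint_{P^*}|f-f_{P^*}|\,d\mu\le C\lambda^k\nu(B_P),\qquad P\in\cQ_k .
\]
For a mixed cell, the left-hand side is at least $\theta$. Hence $\limsup_{r\to0}r^{-D}\nu(B(x,r))\ge c$ at every $x\in\Sigma_E$. By Lemma \ref{lem:density}(a) we have $\cH^D(\Sigma_E)\le CM$, and by the first part of the proof the same bound holds for $\partial^*E$.
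\end{proof}

It remains to produce sets of finite perimeter and to identify $D$.

\begin{lemma}\label{lem:exist}
For every $U\subset\cQ_k$ there is a measurable set $A\subset X$ that contains the part of $X$ in $U$, is contained in $\bigcup_{P\in U}P^*$, and satisfies
\[
\cH^D(\partial^*A)\le C\lambda^{-k}\cE(U).
\]
\end{lemma}
\begin{proof}
Let $M:=\lambda^{-k}\cE(U)$, and let $u^n$ be the characteristic function of $U^{[n]}$, so that $V_{k+n}(u^n)\le CM$. By \eqref{eq:WM}, for $j<k+n$ we have
\[
V_j(u^n)\le CM\qquad\text{and}\qquad\Vert u^n-(u^n)_j\Vert_{L^1(X)}\le C\ell^{-j\alpha}M.
\]
By the second estimate, a subsequence converges in $L^1(X)$. The limit is the characteristic function of a set $A$ with the stated inclusions. By the first estimate, $V_j(\chi_A)\le CM$ for all $j$. Now apply Theorem \ref{thm:lower}.
\end{proof}

\begin{proposition}\label{prop:tH}
We have $D=\dim_{tH}X-1$.
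\end{proposition}
\begin{proof}
Every basis of $X$ contains a set $O$ with $0<\mu(O)<1$. Since $\partial^*O\subset\partial O$, inequality \eqref{eq:iso} with $P=[0,1]^d$ shows that $\cH^D(\partial O)>0$. Thus $\dim_{tH}X\ge D+1$.

Conversely, fix $n\ge1$ and a $k$-cell $P$. Define $A_0:=\{P\}$ and $A_{j+1}:=A_j^{[n]}$. Then $A_j$ consists of cells of side $s_j:=\ell^{-k-jn}$, and $\cE(A_j)\le C(C\lambda^n)^j$. Let $O$ be the set of points of $X$ that lie in a cell of some $A_j$. By Lemma \ref{lem:refine}, $O$ is open in $X$, contains $X\cap P$, and lies within distance $2s_j$ of $A_j$ for every $j$. In particular, the sets $O$ form a basis as $P$ varies.

A point of $\partial O$ lies in a $(k+jn)$-cell outside $A_j$, and within distance $2s_j$ of $A_j$. By Lemma \ref{lem:cells}(c), it lies within distance $Cs_j$ of a boundary pair of $A_j$. Therefore
\[
\dim_H\partial O\le\frac{\log(C\lambda^n)}{n\log\ell},
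\]
and the right-hand side tends to $D$ as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:tH}, our exponents are those of \eqref{eq:exponents}. The upper bound and \eqref{eq:SP} are given by Theorem \ref{thm:upper}. The lower bound follows from Theorem \ref{thm:lower}, \eqref{eq:coarea}, and Fatou's lemma. In particular, $\BV(X)$ is a vector space. If $K\subset X$ is compact, apply Lemma \ref{lem:exist} to the $k$-cells meeting $K$. The resulting BV functions converge to $\chi_K$ in $L^1(X)$ as $k\to\infty$, and density follows.
\end{proof}

\section{Corollaries}\label{sec:cor}

Since \eqref{eq:main} controls every small scale, it passes to averages over scales. This covers mollifiers of the kind considered in \cite{LPZ}.

\begin{corollary}\label{cor:mollifiers}
Let $\nu_i$ be probability measures on $(0,\infty)$ with $\nu_i((\delta,\infty))\to0$ for every $\delta>0$. Suppose that $\rho_i(x,y)$ is comparable, with a constant $C_\rho$ independent of $i$, to
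\[
\int_{(|x-y|,\infty)}\frac{|x-y|^\alpha}{r^\alpha\mu(B(y,r))}\,d\nu_i(r).
\]
Then for every $f\in L^1(X)$, the lower and upper limits of
\[
\int_X\int_X\frac{|f(x)-f(y)|}{|x-y|^\alpha}\rho_i(x,y)\,d\mu(x)\,d\mu(y)
\]
are comparable to $\Vert Df\Vert(X)$, with constants depending only on $X$ and $C_\rho$. In particular, this holds as $s\nearrow\alpha$ for
\[
(\alpha-s)\int_X\int_X\frac{|f(x)-f(y)|}{|x-y|^{Q+s}}\,d\mu(x)\,d\mu(y).
\]
\end{corollary}
\begin{proof}
By Fubini's theorem, the first functional is comparable to $\int J_r(f)\,d\nu_i(r)$, and so \eqref{eq:main} applies. For the second, use the probability measure on $(0,2)$ with density $(\alpha-s)2^{s-\alpha}r^{\alpha-s-1}$.
\end{proof}

Let $p_t$ be the heat kernel of Brownian motion on $X$, and let $d_w\ge2$ be its walk dimension. By Barlow--Bass \cite{BB}, see also \cite{BBKT}, for $0<t\le1$ the kernel is bounded above and below by expressions of the form
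\[
C_1t^{-Q/d_w}\exp\big(-C_2(|x-y|^{d_w}/t)^{1/(d_w-1)}\big).
\]
For $f\in L^1(X)$, put
\[
H_t(f):=\int_X\int_X|f(x)-f(y)|\,p_t(x,y)\,d\mu(x)\,d\mu(y).
\]
The following gives the value of the critical exponent conjectured in \cite{ABCRST}.

\begin{corollary}\label{cor:heat}
Let
\[
\beta:=\frac{\dim_HX-\dim_{tH}X+1}{d_w}.
\]
For every $f\in L^1(X)$,
\[
C^{-1}\Vert Df\Vert(X)\le\liminf_{t\to0}t^{-\beta}H_t(f)\le\sup_{0<t\le1}t^{-\beta}H_t(f)\le C\Vert Df\Vert(X).
\]
The class of functions with $\sup_{0<t\le1}t^{-b}H_t(f)<\infty$ is dense in $L^1(X)$ if $b\le\beta$, and consists of the constants if $b>\beta$.
\end{corollary}
\begin{proof}
Let $r=t^{1/d_w}$, so that $t^\beta=r^\alpha$. The heat kernel bounds give
\[
cJ_r(f)\le t^{-\beta}H_t(f)\le C\sum_{j=0}^\infty2^{j(Q+\alpha)}e^{-c2^j}J_{2^jr}(f).
\]
Now apply Theorem \ref{thm:main}. If $b>\beta$, then every $f$ in the class has $\Vert Df\Vert(X)=0$, and so it is constant by \eqref{eq:SP}.
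\end{proof}

We make no claim about the weak Bakry--\'Emery condition itself.

\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

In this section $X$ is the standard carpet. Its middle column of width $3^{-n}$ contains $2^n$ cells. By \eqref{eq:cn crude} we have $c_n=2^n$, and so $\lambda=2$.

The idea is to regard a boundary as a path that moves through the holes at no cost. When the scale is divided by three, each step of the path splits into at least two steps. It splits into three unless it passes through a new hole in a prescribed way. Finite perimeter leaves room only for a summable proportion of such extra steps.

A \emph{hole} is the closure of a component of $\R^2\setminus X$. A hole of side $3^{-j}$ has level $j$, and the unbounded hole has level $0$. Distinct holes are disjoint. Each $k$-cell $w$ contains exactly one hole $H(w)$ of level $k+1$.

Let $\cG_k$ be the graph whose vertices are the $k$-cells and the holes of level at most $k$, two vertices being adjacent if they meet. Disjoint vertices of $\cG_k$ are at distance at least $3^{-k}$. For $k\le n$, each vertex $z$ of $\cG_n$ is contained in a unique vertex $z^{(k)}$ of $\cG_k$.

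\begin{definition}
A simple path $(z_a,\dots,z_b)$ in $\cG_n$ is a \emph{$k$-link} if its \emph{ends} $z_a^{(k)}$ and $z_b^{(k)}$ are disjoint, and for $a<j<b$ the vertex $z_j^{(k)}$ is a cell different from both ends. The vertices $z_j$ with $a<j<b$ form the \emph{interior} of the path.
\end{definition}

A simple path that has disjoint ends, and no hole of level at most $k$ in its interior, contains a $k$-link. To see this, start at the last visit to the first end and stop at the next visit to the second.

We call a $k$-link with $k<n$ \emph{regular} if
\begin{itemize}
\item its interior contains exactly one hole of level $k+1$, say $H(w)$;
\item the $k$-cell $w$ meets both ends;
\item the interior lies within distance $2\cdot3^{-k}$ of $H(w)$.
\end{itemize}
We then call $w$ the \emph{cell of the link}.

\begin{lemma}\label{lem:split}
Let $k<n$. Cutting a regular $k$-link at $H(w)$ gives two $(k+1)$-links. Every other $k$-link contains three $(k+1)$-links with disjoint interiors.
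\end{lemma}
\begin{proof}
Suppose that the interior contains $m$ holes of level $k+1$. They lie in the interiors of $k$-cells different from the ends, and so they are disjoint from the ends. If $m\ge1$, cutting at these holes gives $m+1$ links of level $k+1$. This settles the regular case and the case $m\ge2$.

In the remaining cases, after reversing the direction if necessary, there are a subpath $(z_a,\dots,z_b)$ with no hole of level at most $k+1$ in its interior, and a vertex $S$ of $\cG_k$ or $\cG_{k+1}$, such that
\[
z_a^{(k+1)}\subset S\qquad\text{and}\qquad\dist(z_b^{(k+1)},S)\ge3^{-k}.
\]
Indeed, if $m=0$, take the whole link and let $S$ be an end. If $m=1$ and $w$ misses an end $S$, take the part between $S$ and $H(w)$. If $m=1$ and the third condition fails, take the part between $S=H(w)$ and a vertex violating it.

Define the integers $e_j:=3^{k+1}\dist(z_j^{(k+1)},S)$ for $j>a$, and let $e_a:=-1$. Then $e_{j+1}\le e_j+1$ and $e_b\ge3$. For $i=0,1,2$, let $b_i$ be the first index with $e_{b_i}\ge i+1$, and let $a_i$ be the last earlier index with $e_{a_i}\le i-1$. The vertices $z_{a_i}^{(k+1)}$ and $z_{b_i}^{(k+1)}$ are disjoint, and so the subpath between these indices contains a $(k+1)$-link. On its interior we have $e_j=i$. Thus the three interiors are disjoint.
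\end{proof}

Given $E\subset X$, let $Z_n$ be the family of cells that belong to a boundary pair of the family $U_n$ from Section \ref{sec:upper}. These cells are mixed. By Lemma \ref{lem:mixed} and bounded overlap, for every open set $O\subset\R^2$ we have
\begin{equation}\label{eq:count}
2^{-n}\#\{q\in Z_n\colon B_q\subset O\}\le C\,\cH^D(\partial^*E\cap O).
\end{equation}

\begin{lemma}\label{lem:root}
Suppose that $0<\eps\le\mu(E)\le1-\eps$ and $\cH^D(\partial^*E)\le M<\infty$. There is $k_0=k_0(\eps,M)$ such that for all large $n$, the graph $\cG_n$ has a $k_0$-link all of whose vertices are holes or members of $Z_n$.
\end{lemma}
\begin{proof}
Consider the face-connected components $A$ of $\cQ_n\setminus Z_n$. Each of them is contained in $U_n$ or is disjoint from $U_n$. By Lemma \ref{lem:cells}(b), every boundary pair of a component meets a cell of $Z_n$. Hence \eqref{eq:count} gives $\sum_A\cE(A)\le CM2^n$, and also $\mu(Z_n)\to0$.

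Let $0<\eta\le1/18$. If $\mu(A)\le\eta$, then the set given by Lemma \ref{lem:exist} has measure between $\mu(A)$ and $1/2$. By \eqref{eq:iso} we get $\mu(A)^{D/Q}\le C2^{-n}\cE(A)$. The components of measure at most $\eta$ therefore have total measure at most $CM\eta^{1-D/Q}$. Choose $\eta$ so that this is less than $\eps/2$. For large $n$ there are then two components $A$ and $A'$ of measure greater than $\eta$, one inside $U_n$ and one outside.

We work in the sphere, adding the point at infinity to the unbounded hole. The union of $Z_n$ and of the holes of level at most $n$ separates the interior of $A$ from the interior of $A'$, and both interiors are connected. Let $T_1,T_2,\dots$ be the finitely many components of the union of $Z_n$ and of the holes with levels in $(k_0,n]$. Suppose that the required link does not exist. Then each $T_j$ has diameter at most $2\cdot3^{-k_0}$, and meets at most one hole of level at most $k_0$. Let $F_j$ be the union of $T_j$ with that hole, if there is one, and let $F_j:=T_j$ otherwise.

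We use Janiszewski's theorem \cite{New}: if two compact subsets of the sphere have connected or empty intersection, and neither separates two given points, then their union does not separate these points. Apply it first to the sets $F_j$ containing the same hole, and then to the resulting disjoint sets and the remaining holes. A single hole separates no points, and so some $F_j$ separates the interiors of $A$ and $A'$.

At most $C$ of the $k_0$-cells meet $T_j$. Let $G$ be the family of the other $k_0$-cells whose interiors lie in the same component of the complement of $F_j$ as the interior of $A$. If two $k_0$-cells share a side and neither meets $T_j$, then both or neither belong to $G$. By Lemma \ref{lem:cells}(b), it follows that $\cE(G)\le C$. On the other hand, $G$ and its complement both have measure at least $\eta-C8^{-k_0}$. Proposition \ref{prop:PI} now gives $\eta\le C2^{-k_0}$, which is false for large $k_0$.
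\end{proof}

\begin{proposition}\label{prop:piece}
Under the assumptions of Lemma \ref{lem:root}, we have
\[
\cH^D(\partial^*E\cap L)\ge c(\eps,M)>0 .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: a tree of links.}
For large $n$, start with the link from Lemma \ref{lem:root} and apply Lemma \ref{lem:split} repeatedly. Each regular link has two children, and each irregular link has three. Let $N_k$ be the number of $k$-links obtained, and let $I_k$ be the number of irregular ones, so that $N_{k+1}=2N_k+I_k$. The $n$-links have disjoint nonempty interiors consisting of cells of $Z_n$. By \eqref{eq:count},
\begin{equation}\label{eq:defect}
\sum_{k=k_0}^{n-1}2^{-k-1}I_k\le2^{-n}N_n\le CM .
\end{equation}

Keep only two children of each link, so as to get a binary tree. Label each node by the two ends of its link, by whether the link is regular, and in the regular case by its cell. Each node has finitely many possible labels, independently of $n$. Along a subsequence of $n$, the label of every node is therefore eventually constant, and we obtain a labeled infinite binary tree. Choose a branch by tossing a fair coin at each node. By \eqref{eq:defect} and the Borel--Cantelli lemma, almost surely all but finitely many nodes on the branch are regular. Denote their cells by $w_k$.

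\emph{Step 2: almost every branch converges to a point of $L$.}
When we pass from a regular node to a child, one end is replaced by $H(w_k)$, and the coin decides which one. If the other end is a hole, it is unchanged. Almost surely each of the two ends is replaced infinitely often, and so eventually both ends are holes. From then on $w_{k+1}$ meets $H(w_k)$, and hence is a child of $w_k$. It also meets the retained end. In particular, the cells $w_k$ shrink to a point $\xi\in X$.

Suppose that $w_{k+1}$ is a corner child of $w_k$. It then meets $H(w_k)$ only at a vertex. If the next toss retains $H(w_k)$, then $w_{k+2}$ must be the child of $w_{k+1}$ at that vertex. Its two ends, $H(w_k)$ and $H(w_{k+1})$, meet it only at two opposite vertices. This property is inherited by all later cells, and so $\xi$ lies on a diagonal of $w_{k+2}$. By the conditional Borel--Cantelli lemma, this happens on almost every branch that has infinitely many corner children.

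On the remaining branches, $w_{k+1}$ is eventually the middle child along a side of $w_k$. It then meets its two ends only in two opposite sides: one side lies on $H(w_k)$, and the other on $\partial w_k$. The cell $w_{k+2}$ is the middle child along one of these two sides. Thus all later cells are centered on the same midline, and $\xi$ lies on it. In both cases $\xi\in L$.

\emph{Step 3: the distribution of $\xi$.}
Let $K\subset L$ be compact, and let $O\supset K$ be open. Let $b_k$ be the number of regular nodes of level $k$ in the infinite tree whose cells meet $K$. By Fatou's lemma,
\[
\mathbb P(\xi\in K)\le\liminf_{k\to\infty}2^{k_0-k}b_k .
\]
Fix a large $k$, and then a large $n$ in our subsequence. Each of these $b_k$ links has at least $2^{n-k}$ cells of $Z_n$ in its interior. All these cells are distinct, and by regularity they lie within distance $C3^{-k}$ of $K$. Hence \eqref{eq:count} gives $2^{-k}b_k\le C\cH^D(\partial^*E\cap O)$. Letting $O$ decrease to $K$, we get
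\[
\mathbb P(\xi\in K)\le C2^{k_0}\cH^D(\partial^*E\cap K).
\]
By Step 2, the supremum of the left-hand side over compact sets $K\subset L$ is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $\sigma$ be the restriction of $\cH^D$ to $\partial^*E$, and suppose that $\sigma(X\setminus L)>0$. By Theorem \ref{thm:lower} and Lemma \ref{lem:density}(b), there is $x\in\Sigma_E\setminus L$ such that
\begin{equation}\label{eq:point}
\sigma(B(x,r))\le Cr^D\ \text{ for small }r,\qquad\sigma(L\cap B(x,r))=o(r^D).
\end{equation}
Let $P$ be a mixed $k$-cell with $x\in B_P$, where $k$ is large.

We claim that in some cell $R\in P^*$ the density of $E$ lies in $[\eps,1-\eps]$, where $\eps>0$ does not depend on $k$. Let $j\ge1$ and $\eps<\min\{\theta,8^{-j}/2\}$, and suppose that there is no such cell. Since $P$ is mixed and $P^*$ is face-connected, two cells of $P^*$ with a common side have densities below $\eps$ and above $1-\eps$. The $3^j$ pairs of $(k+j)$-cells facing each other across this side are boundary pairs of $U_{k+j}$. By \eqref{eq:count} and \eqref{eq:point}, we get $3^j2^{-k-j}\le C2^{-k}$. This is false for a large fixed $j$, which proves the claim.

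Let $F$ be the homothety of $[0,1]^2$ onto $R$, and let $E':=X\cap F^{-1}(E)$. Then $F(\partial^*E')\subset\partial^*E$ and $F(L)\subset L$. Moreover, $\eps\le\mu(E')\le1-\eps$, and $\cH^D(\partial^*E')\le C$ by \eqref{eq:point}. Proposition \ref{prop:piece} gives $\sigma(L\cap R)\ge c2^{-k}$. As $k$ can be arbitrarily large, this contradicts \eqref{eq:point}. Thus $\sigma(X\setminus L)=0$.

Now let $f\in\BV(X)$. Applying the above to almost every set $\{f>t\}$, we see that $\Vert Df\Vert$ is concentrated on $L$. For each $x$, the set $\{t\colon x\in\partial^*\{f>t\}\}$ contains the open interval with endpoints $f^\wedge(x)$ and $f^\vee(x)$, and is contained in the closed one. Since $\cH^D$ is $\sigma$-finite on $L$, Fubini's theorem gives \eqref{eq:jump}. If $f$ is continuous, then $\Vert Df\Vert(X)=0$, and $f$ is constant by \eqref{eq:SP}.
\end{proof}

\section{A counterexample}\label{sec:counter}

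Since Theorem \ref{thm:main} holds on every carpet, one may ask whether BV functions are always of pure jump type. This fails already in the plane.

\begin{example}
Let $d=2$ and $\ell=4$, and obtain $\cQ_1$ by removing the four central squares. Let $K\subset[0,1]$ be the Cantor set of numbers whose digits in base $4$ all belong to $\{1,2\}$. For $a\in K$, the line $\{x_1=a\}$ meets exactly $2^n$ of the $n$-cells, and these form a full layer. Together with \eqref{eq:cn crude}, this shows that $c_n=2^n$ and $D=1/2$. It also shows that
\[
\cH^D(X\cap\{x_1=a\})\le C\qquad\text{for all }a\in K .
\]
Let $g$ be the distribution function of the natural probability measure on $K$, and define $f(x):=g(x_1)$. Then $f$ is continuous and nonconstant. For all but countably many $t\in(0,1)$, the set $g^{-1}(t)$ is a single point $a\in K$, and so
\[
\partial^*\{f>t\}\subset X\cap\{x_1=a\}.
\]
Therefore $\Vert Df\Vert(X)\le C$, and $f\in\BV(X)$. By \eqref{eq:SP} the measure $\Vert Df\Vert$ is nonzero, although $f$ has no jumps.
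\end{example}

\end{document}
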